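\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{problem}{Splitting Problem}
\newtheorem*{maintheorem}{Non-splitting Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}

\title[Topological complete intersections]{Topological complete intersections in $\mathbf P^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
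We construct indecomposable algebraic vector bundles of rank two on $\PP^4_{\mathbb C}$ that are topologically sums of line bundles.
We deduce that a smooth surface in $\PP^4_{\mathbb C}$ can be isotopic to a complete intersection without being isomorphic to one.
\end{abstract}

\maketitle

\noindent\textbf{Disclosure.}
This paper was written by an AI model and has not been refereed.

\section{Introduction}
\label{sec:introduction}

The ground field is $\mathbb C$, and $h$ denotes the hyperplane class of $\PP^n$.
A vector bundle $E$ of rank two on $\PP^n$ is {\it numerically split} if $c(E)=(1+ah)(1+bh)$ for some integers $a,b$.
A smooth subvariety $X\subseteq\PP^n$ of codimension two is a {\it numerical complete intersection} of type $(a,b)$ if $\deg X=ab$ and $\omega_X\simeq\OO_X(a+b-n-1)$.
Serre's correspondence relates the two notions and makes the two questions below equivalent.

\begin{problem}\phantomsection\label{prob:splitting}
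Let $n\geq4$.
Is every numerically split bundle of rank two on $\PP^n$ a sum of line bundles?
Is every numerical complete intersection of codimension two in $\PP^n$ a complete intersection?
\end{problem}

Here is the background to this problem.

For $n=2$ and $n=3$ the answer is no.
On $\PP^3$, counterexamples come from Serre's construction applied to double lines; see \cite{Har78} for the method and \cite{AR76} for the topological classification.
For $n\geq7$ a positive answer is predicted by Hartshorne's conjecture that all bundles of rank two split \cite{Har74}.

On $\PP^4$, Horrocks--Mumford found an indecomposable bundle of rank two \cite{HM73}.
It has $c_1^2-4c_2=-15$, so none of its twists or finite pullbacks is numerically split.
In fact, a numerically split bundle is never stable, by Schwarzenberger's inequality $c_1^2<4c_2$ for stable bundles; see \cite{Sch61,OSS}.
In 1977, Grauert--Schneider stated that every non-stable bundle of rank two on $\PP^n$, $n\geq4$, splits \cite{GS77}.
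This would answer the problem positively, but their proof has a gap; see \cite{OSS}.
Splitting was later proved in restricted numerical ranges by Ran, Ballico--Chiantini and Holme--Schneider \cite{Ran83,BC83,HS85}.

In positive characteristic, Mohan Kumar and Kumar--Peterson--Rao constructed further bundles of rank two on $\PP^4$ \cite{MK97,KPR02}.
Their constructions depend on the Frobenius map.
Mohan Kumar also showed that, in positive characteristic, a smooth limit of complete intersection space curves need not be a complete intersection \cite{MK91}.
Whether this can happen over $\mathbb C$ is a question of Koll\'ar and Peskine; see \cite[Question~1.1]{Kum12}.

We give a negative answer to the \hyperref[prob:splitting]{Splitting Problem} for $n=4$.
The answer stays negative when equality of numerical invariants is strengthened to an ambient isotopy.

\begin{maintheorem}\phantomsection\label{thm:main}
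Let $m$ be a positive integer.
\begin{enumerate}
\item There is an indecomposable algebraic bundle of rank two on $\PP^4$ with the Chern classes of $\OO\oplus\OO(72m)$.
\item There is an indecomposable algebraic bundle of rank two on $\PP^4$ that is isomorphic to $\OO\oplus\OO(288m)$ as a $C^\infty$ complex vector bundle.
\item For $a\gg0$, every smooth complete intersection of type $(a,a+288m)$ in $\PP^4$ is carried by a smooth isotopy of $\PP^4$ onto a smooth algebraic surface $X$ that is not isomorphic to a complete intersection in any projective space.
The surface $X$ is a numerical complete intersection of the same type.
\end{enumerate}
\end{maintheorem}

The isotopy in (3) is not an algebraic deformation.
Thus the theorem does not answer the question of Koll\'ar and Peskine, and it makes no assertion for $n\geq5$.

\begin{remark}\label{rem:ground-field}
Part (1) holds, with the same proof, over every algebraically closed field of characteristic different from two.
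Only the case $j=1$ of the construction below is used, and then all formulas have coefficients in $\mathbb Z[1/2]$.
\end{remark}

The construction writes the monomial $(xyz)^r$ as a determinant in two ways: once for a $3\times3$ Hankel matrix and once for a $2\times2$ matrix.

\begin{setup}
\label{setup:standing}
The data are the following.
\begin{itemize}
\item Integers $0<j<r$ and $d>0$ such that $r$ divides $3jd$.
\item $e=rd$, $u=3jd$, $v=3(r-j)d$, so that $u+v=3e$.
\item $D$, $H$, $\ell$, $\ell'$, the modules $N$, $\Lambda$, and the sheaf $\mathcal G$.
\end{itemize}
The objects in the last item are defined as follows.
Let $R$ be the homogeneous coordinate ring of $\PP^4$ and $K$ its fraction field.
Let $x,y,z,t,w$ be powers of the five coordinates, with
\[
 \deg x=\deg y=\deg z=d,\qquad \deg t=u/r,\qquad \deg w=v/r.
\]
Write $P_k$ for the free $R$-module of forms of degree $k$ in two auxiliary variables $s_1,s_2$.
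All modules are graded by the degree in $R$ alone.

Define $\gamma:P_4\to R$ by $\gamma(s_1^{4-i}s_2^i)=\gamma_i$, where
\[
 (\gamma_0,\ldots,\gamma_4)
 =\Bigl(z^r,\ \frac{x^r+y^r}2,\ 0,\ \frac{x^r-y^r}2,\ -z^r\Bigr).
\]
Define $H:P_2\to P_2^\vee$ by $H(f)(f')=\gamma(ff')$.
In the monomial bases,
\begin{equation}\label{eq:hankel}
 H=\begin{pmatrix}\gamma_0&\gamma_1&0\\ \gamma_1&0&\gamma_3\\ 0&\gamma_3&\gamma_4\end{pmatrix},
 \qquad
 D:=\det H=z^r(\gamma_1^2-\gamma_3^2)=(xyz)^r.
\end{equation}
Let $\zeta$ be a primitive $r$-th root of unity and put
\[
 G=\prod_{i=0}^{j-1}(tw-\zeta^ixyz),\qquad
 G'=\frac{(tw)^r-(xyz)^r}{G},
\]
\[
 \ell=t^rs_1+Gs_2,\qquad \ell'=G's_1+w^rs_2.
\]
Then $\ell,\ell'\in P_1$ are homogeneous of degrees $u,v$, and
\begin{equation}\label{eq:second-determinant}
 \det(\ell,\ell')=(tw)^r-GG'=D.
\end{equation}

Extend $\gamma$ and $H$ linearly over $K$, and set
\[
 N=H^{-1}(P_2^\vee)\subseteq P_2\otimes K,\qquad
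 \Lambda=P_3+\ell N+\ell'N\subseteq P_3\otimes K.
\]
Thus $N\simeq R(e)^{\oplus3}$ and $DN\subseteq P_2\subseteq N$.
Since $\gamma(NP_2)\subseteq R$, the formula $\Phi(g)(\lambda)=\gamma(g\lambda)$ defines a map of graded modules
\[
 \Phi:\Lambda\longrightarrow P_1^\vee(e).
\]
Let $\mathcal G$ be the sheaf on $\PP^4$ associated with $\ker\Phi$.
\end{setup}

\begin{proof}[Proof of the {\hyperref[thm:main]{Non-splitting Theorem}}]
Take $(r,j,d)=(36,1,12m)$ in Setup~\ref{setup:standing}, so that
\[
 e=432m,\qquad u=36m,\qquad v=1260m.
\]
By Lemma~\ref{lem:free}, $\mathcal G$ is a vector bundle of rank two.
Lemmas~\ref{lem:chern} and~\ref{lem:section} give
\[
 c(\mathcal G)=1+432m\,h+45360m^2h^2=(1+180m\,h)(1+252m\,h)
\]
and $H^0(\mathcal G(-324m))\neq0$.
Hence $E=\mathcal G(-180m)$ has the Chern classes of $\OO\oplus\OO(72m)$, and $H^0(E(-144m))\neq0$.
If $E$ were decomposable, it would be $\OO\oplus\OO(72m)$, which has no such section.
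This proves (1).

Let $F$ be the pullback of $E$ by the map that raises each coordinate to the fourth power.
By Lemma~\ref{lem:topology}, $F$ is smoothly isomorphic to $\OO\oplus\OO(288m)$.
It is indecomposable because $H^0(F(-576m))\neq0$.
This proves (2).

For $a\gg0$, Lemma~\ref{lem:isotopy} gives a transverse algebraic section of $F(a)$ whose zero set $X$ is ambiently isotopic to a smooth complete intersection of type $(a,a+288m)$.
All smooth complete intersections of this type are ambiently isotopic, as they form a connected family.
We have $\deg X=a(a+288m)$ and, by adjunction, $\omega_X\simeq\OO_X(2a+288m-5)$.
Consider the Koszul sequence
\[
 0\longrightarrow\OO\longrightarrow F(a)\longrightarrow\mathcal I_X(2a+288m)\longrightarrow0.
\]
If $X$ were a complete intersection in $\PP^4$, every twist of $F$ would have $H^1=H^2=0$.
Every twist would then have $H^3=0$ by Serre duality, since $F^\vee$ is a twist of $F$.
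Horrocks' criterion, that a bundle without intermediate cohomology splits \cite{OSS}, would contradict (2).

Finally, suppose that $X$ has some other nondegenerate embedding as a complete intersection, with hyperplane bundle $L$.
By the Lefschetz theorem, a smooth complete intersection surface is simply connected and has indivisible hyperplane class.
So $\Pic X$ embeds in the torsion-free group $H^2(X,\mathbb Z)$, where $L$ is indivisible; so is $\OO_X(1)$, by the isotopy.
Both have $\omega_X$ as a positive multiple, and hence $L\simeq\OO_X(1)$.
For $a\gg0$, the Koszul sequence gives $H^0(\mathcal I_X(1))=H^1(\mathcal I_X(1))=0$.
Both embeddings are therefore given by the complete linear system $|L|$, and $X$ is a complete intersection in $\PP^4$.
This was excluded above.
\end{proof}

\section{A lattice of binary cubics}
\label{sec:lattice}

The ingredients of Setup~\ref{setup:standing} have classical origins.
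The restriction of $\Phi$ to $P_3$ is a rectangular Hankel matrix of the kind that defines Schwarzenberger's bundles \cite{Sch61}.
For $r=2$, the matrix of $\ell,\ell'$ is, up to signs, a homogeneous form of Cohn's matrix \cite{Coh66}.
Low-rank bundles are extracted from auxiliary bundles of rank four in \cite{KPR02}, and also in the description of the Cayley bundles on the five-dimensional quadric \cite{Ott90}.
That quadric is the locus where a generic $2\times2$ Hankel determinant equals a generic $2\times2$ determinant.

The next lemma produces the bundle.
Its proof gives a basis of $\Lambda$ wherever one of the two matrices has corank at most one.

\begin{lemma}\label{lem:free}
In Setup~\ref{setup:standing}, the sheaf $\widetilde\Lambda$ is locally free of rank four, and
\begin{equation}\label{eq:presentation}
 0\longrightarrow\mathcal G\longrightarrow\widetilde\Lambda
 \xrightarrow{\ \Phi\ }\OO(e)^{\oplus2}\longrightarrow0
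\end{equation}
is exact.
In particular, $\mathcal G$ is locally free of rank two.
\end{lemma}

\begin{proof}
Let $A$ be the localization of $R$ at a prime other than the irrelevant ideal.
We localize all modules without changing notation, and use a bar for reduction to the residue field.
We must show that $\Lambda$ is free of rank four and that $\Phi$ is surjective.

The principal $2\times2$ minors of $H$ are $-\gamma_1^2$, $-\gamma_3^2$ and $-z^{2r}$.
If $\overline H$ has rank at most one, then $\bar x=\bar y=\bar z=0$.
In that case $\bar t\neq0$ or $\bar w\neq0$, so $\bar\ell\neq0$ or $\bar\ell'\neq0$.
The following two cases are therefore exhaustive.

\smallskip
\noindent{\it Case 1: $\bar\ell\neq0$ or $\bar\ell'\neq0$.}
Assume that $\bar\ell\neq0$; the other possibility is symmetric.
Choose $\mu\in P_1$ with $\det(\ell,\mu)=1$.
By \eqref{eq:second-determinant},
\begin{equation}\label{eq:ell-prime}
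 \ell'=\alpha\ell+D\mu\qquad\text{for some }\alpha\in A.
\end{equation}
Since $DN\subseteq P_2$, we get $\ell'N\subseteq\ell N+P_3$.
Moreover $P_3=\ell P_2\oplus A\mu^3$ and $P_2\subseteq N$.
Hence
\[
 \Lambda=\ell N\oplus A\mu^3,
\]
which is free of rank four.
For $f\in N$ and $\lambda\in P_1$ we have $\Phi(\ell f)(\lambda)=H(f)(\ell\lambda)$.
Under the isomorphism $H:N\to P_2^\vee$, the map $f\mapsto\Phi(\ell f)$ is thus the transpose of multiplication $\ell:P_1\to P_2$.
This multiplication is a split injection, so $\Phi$ is surjective.

\smallskip
\noindent{\it Case 2: $\overline H$ has rank at least two.}
Row and column operations over $A$ bring $H$ to the form $\diag(1,1,D)$.
Hence
\[
 N=P_2+A\,\frac fD
\]
for a member $f$ of a basis of $P_2$.
As $\bar f\neq0$, multiplication $f:P_1\to P_3$ is injective over the residue field.
So $P_3=fP_1\oplus C$ with $C$ free of rank two.
Cramer's rule and \eqref{eq:second-determinant} give $DP_1\subseteq A\ell+A\ell'$.
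It follows that
\begin{equation}\label{eq:second-basis}
 \Lambda=P_3+\frac fD(A\ell+A\ell')
 =A\,\frac{f\ell}D\oplus A\,\frac{f\ell'}D\oplus C.
\end{equation}
The sum is direct because $\ell,\ell'$ are a basis of $P_1\otimes K$.
Thus $\Lambda$ is free of rank four.

Here already $\Phi|_{P_3}$ is surjective.
Otherwise some nonzero $\bar\lambda\in\overline P_1$ would satisfy $\bar\gamma(\bar\lambda\overline P_3)=0$.
The two-dimensional space $\bar\lambda\overline P_1$ would then lie in the kernel of $\overline H$, which has dimension at most one.
\end{proof}

\section{Chern classes and a section}
\label{sec:chern}

The two lemmas of this section show that $\mathcal G$ can be numerically split without being split.
The first compares $\widetilde\Lambda$ with the trivial bundle $\widetilde P_3$ along the divisor $\Delta=\{D=0\}$, taken with its nonreduced structure.

\begin{lemma}\label{lem:chern}
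In Setup~\ref{setup:standing}, we have $c(\mathcal G)=1+eh+uv\,h^2$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ and $\mathcal J$ be the sheaves on $\Delta$ associated with
\[
 N/P_2\qquad\text{and}\qquad(R\ell+R\ell')/DP_1.
\]
Multiplication of binary forms induces a surjection
\begin{equation}\label{eq:product}
 \mathcal Q\otimes\mathcal J\longrightarrow\widetilde\Lambda/\widetilde P_3.
\end{equation}
Let $U\subseteq\PP^4$ be the complement of the curves $\{x=y=z=0\}$ and $\{t=w=xyz=0\}$.
The second curve is the common zero set of the coefficients of $\ell$ and $\ell'$.
So both cases of the proof of Lemma~\ref{lem:free} apply at every point of $U$.
Case~2 shows that $\mathcal Q$ is invertible on $\Delta\cap U$, with local generator $f/D$, and \eqref{eq:second-basis} shows that \eqref{eq:product} is an isomorphism on $U$.
By \eqref{eq:ell-prime}, the sheaf $\mathcal J$ is also invertible on $\Delta\cap U$.

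Choose a general plane $\Pi\subseteq\PP^4$.
It lies in $U$ and meets $\Delta$ in a curve $B$.
Since $D|_\Pi\neq0$, invertible sheaves on $\Delta\cap U$ are Tor-independent of $\OO_\Pi$.
In the Grothendieck group of $\Pi$ we therefore have
\begin{align*}
 [\mathcal Q|_B]&=3[\OO(e)]-3[\OO],\\
 [\mathcal J|_B]&=[\OO(-u)]+[\OO(-v)]-2[\OO(-3e)],\\
 [\OO_B]&=[\OO]-[\OO(-3e)],\\
 [\widetilde\Lambda|_\Pi]&=4[\OO]+[(\mathcal Q\otimes\mathcal J)|_B].
\end{align*}
A class on $\Pi$ is determined by its rank, first Chern class and Euler characteristic.
The degree $\chi(\,\cdot\,)-\chi(\OO_B)$ is additive on line bundles of the projective curve $B$, reduced or not.
Hence
\[
 [(\mathcal Q\otimes\mathcal J)|_B]=[\mathcal Q|_B]+[\mathcal J|_B]-[\OO_B].
\]
Together with \eqref{eq:presentation}, this yields
\[
 [\mathcal G|_\Pi]=[\OO(e)]+[\OO(-u)]+[\OO(-v)]-[\OO(-3e)].
\]
Since $u+v=3e$ and $h^3=0$ on $\Pi$, we obtain
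\[
 c(\mathcal G|_\Pi)=(1+eh)\,\frac{1-3eh+uv\,h^2}{1-3eh}=1+eh+uv\,h^2.
\]
Restriction to $\Pi$ determines $c_1$ and $c_2$, and $\mathcal G$ has rank two.
\end{proof}

\begin{lemma}\label{lem:section}
In Setup~\ref{setup:standing}, we have $H^0(\PP^4,\mathcal G(3u-e))\neq0$.
\end{lemma}

\begin{proof}
Let $\varphi\in P_2^\vee$ be evaluation at $(s_1,s_2)=(-G,t^r)$.
It is nonzero, has degree $2u$, and vanishes on $\ell P_1$.
The element
\[
 \sigma=\ell\,H^{-1}(\varphi)\in\ell N\subseteq\Lambda
\]
is nonzero of degree $3u-e$.
For every $\lambda\in P_1$ we have $\Phi(\sigma)(\lambda)=\varphi(\ell\lambda)=0$.
So $\sigma$ is a nonzero element of the torsion-free module $\ker\Phi$.
\end{proof}

\begin{remark}\label{rem:family}
The choice $(r,j)=(36,1)$ is the case $p=q=1$ of an infinite family.
For positive integers $p,q$, take $r=6(p+q)(p+2q)$ and $j=pq$.
Lemma~\ref{lem:chern} gives
\[
 c\bigl(\mathcal G(3u-e)\bigr)=(1-6dp^2h)(1-12dq^2h).
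\]
Both Chern roots are negative, so Lemma~\ref{lem:section} shows that none of these numerically split bundles splits.
\end{remark}

\section{From Chern classes to isotopies}
\label{sec:isotopy}

Let $\psi_k:\PP^4\to\PP^4$ raise each coordinate to the $k$-th power.
The following lemma is the step from part (1) to part (2) of the \hyperref[thm:main]{Non-splitting Theorem}.

\begin{lemma}\label{lem:topology}
Let $E_0,E_1$ be smooth complex vector bundles of rank two on $\PP^4$ with the same Chern classes.
Then $\psi_4^*E_0$ and $\psi_4^*E_1$ are smoothly isomorphic.
\end{lemma}

\begin{proof}
Use the cell structure whose skeleta are the coordinate subspaces $\PP^0\subset\cdots\subset\PP^4$.
Topological bundles of rank two on $\PP^2$ are determined by their Chern classes, so $E_0|_{\PP^2}\simeq E_1|_{\PP^2}$.
The obstruction to extending an isomorphism from $\PP^{i-1}$ to $\PP^i$ is natural under pullback and lies in
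\[
 H^{2i}\bigl(\PP^i,\PP^{i-1};\pi_{2i-1}(U(2))\bigr).
\]
For $i=3,4$ this group is $\mathbb Z/2$, since $\pi_5(S^3)\simeq\pi_7(S^3)\simeq\mathbb Z/2$.
The map $\psi_2$ preserves the skeleta and acts on the group as multiplication by $2^i$.
So the isomorphism extends to $\PP^3$ after one pullback by $\psi_2$, and to $\PP^4$ after a second one.
A continuous isomorphism can be approximated by a smooth one.
\end{proof}

Let $g$ be the Fubini--Study metric, normalized by the curvature of $\OO(1)$, and let $W$ be a smooth Hermitian bundle on $\PP^4$ with a unitary connection $\nabla$.
For sections of $W(k)$, all derivatives, distances and volumes are measured in the metric $kg$.
Auroux's theorem \cite[Section~1]{Aur97}, which extends Donaldson's theorem for line bundles \cite{Don96}, gives constants $C,\eta>0$ and, for all large $k$, smooth sections $\theta_k$ of $W(k)$ with the following properties.
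First,
\begin{equation}\label{eq:auroux}
 |\theta_k|+|\nabla\theta_k|\leq C,\qquad
 |\nabla^{0,1}\theta_k|+|\nabla\nabla^{0,1}\theta_k|\leq Ck^{-1/2}.
\end{equation}
Second, wherever $|\theta_k|<\eta$, the map $\nabla\theta_k$ has a right inverse of norm at most $\eta^{-1}$.

The last lemma supplies the isotopy in part (3).
As Donaldson does in the K\"ahler case, we pass from approximately holomorphic sections to holomorphic ones.
We do so for two holomorphic structures, starting from the same section $\theta_k$.

\begin{lemma}\label{lem:isotopy}
Let $F_0,F_1$ be algebraic bundles of rank two on $\PP^4$ that are smoothly isomorphic.
For $k\gg0$, there are algebraic sections of $F_0(k)$ and $F_1(k)$, transverse to zero, whose zero sets are related by a smooth isotopy of $\PP^4$.
\end{lemma}

\begin{proof}
Regard $F_0,F_1$ as holomorphic structures $\bar\partial_0,\bar\partial_1$ on one Hermitian bundle $W$, and take $\nabla$ and $\theta_k$ as above.
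Constants below do not depend on $k$ or on the point considered.

\begin{claim}\label{claim:correction}
For $i=0,1$ and $k\gg0$, there is a smooth section $\xi_i$ of $W(k)$ with
\[
 \bar\partial_i\xi_i=\bar\partial_i\theta_k,\qquad
 |\xi_i|+|\nabla\xi_i|\leq Ck^{-1/2}.
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:correction}]
The difference $\bar\partial_i-\nabla^{0,1}$ is a fixed one-form with values in $\operatorname{End}W$, so its $C^1$ norm for $kg$ is $O(k^{-1/2})$.
By \eqref{eq:auroux}, the $\bar\partial_i$-closed form $\alpha=\bar\partial_i\theta_k$ has $C^1$ norm $O(k^{-1/2})$.

Put $T=\bar\partial_i+\bar\partial_i^*$.
Since $\OO(1)$ is positive, the Bochner--Kodaira--Nakano inequality gives $c>0$ such that, for large $k$,
\begin{equation}\label{eq:gap}
 \|T\beta\|^2\geq c\|\beta\|^2
\end{equation}
for all $(0,1)$-forms $\beta$ with values in $W(k)$.
Here $\|\cdot\|$ is the $L^2$ norm.
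Let $\beta$ solve $T^2\beta=\alpha$.
Then $\bar\partial_i\beta$ is harmonic and exact, hence zero.
So $\xi_i=T\beta=\bar\partial_i^*\beta$ satisfies $\bar\partial_i\xi_i=\alpha$.

For the pointwise bound we use the standard exponential weight argument of Agmon.
Fix a point $p$ and put $\rho=\exp(-\varepsilon\operatorname{dist}(p,\cdot))$.
The commutator $[T,\rho]$ has order zero and pointwise norm at most $C\varepsilon\rho$.
Integration by parts gives
\[
 \|T(\rho\beta)\|^2
 =\operatorname{Re}\langle T^2\beta,\rho^2\beta\rangle+\|[T,\rho]\beta\|^2
 \leq\|\rho\alpha\|\,\|\rho\beta\|+C\varepsilon^2\|\rho\beta\|^2.
\]
Fix $\varepsilon$ small and apply \eqref{eq:gap} to $\rho\beta$.
We get $\|\rho\beta\|+\|T(\rho\beta)\|\leq C\|\rho\alpha\|$, and hence $\|\rho\xi_i\|\leq C\|\rho\alpha\|$.
A ball of radius $\tau$ for $kg$ has volume at most $C\tau^8$.
So $\int\rho^2\leq C$, and $\|\rho\alpha\|\leq Ck^{-1/2}$.

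On the unit ball $B_p$ about $p$, the metric $kg$ and the bundle $F_i(k)$ have uniformly bounded geometry.
The interior elliptic estimate for $\bar\partial_i$ gives
\[
 |\xi_i(p)|+|\nabla\xi_i(p)|
 \leq C\bigl(\|\xi_i\|_{L^2(B_p)}+\|\alpha\|_{C^1(B_p)}\bigr)
 \leq Ck^{-1/2}.\qedhere
\]
\end{proof}

The section $\theta_k-\xi_i$ of $F_i(k)$ is holomorphic, hence algebraic.
Consider the path of smooth sections
\[
 \theta_k-(1-\tau)\xi_0-\tau\xi_1,\qquad 0\leq\tau\leq1.
\]
For large $k$, Claim~\ref{claim:correction} puts each of them within $\eta/2$ of $\theta_k$ in the $C^1$ norm.
At any of its zeros we then have $|\theta_k|<\eta$, and its derivative is surjective by the bound on the right inverse of $\nabla\theta_k$.
So every section in the path is transverse to zero.
The zero sets form a smooth family of compact submanifolds, and the isotopy extension theorem completes the proof.
\end{proof}

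\end{document}
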